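\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\sS}{\mathbb{S}^2}
\newcommand{\E}{\mathcal{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{Global existence and partial regularity for the Ball--Majumdar and
Oseen--Frank flows with general elastic constants in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

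\begin{abstract}
We study the three-dimensional gradient flow of the Landau--de Gennes energy with the Ball--Majumdar potential. The elastic energy may be anisotropic and may contain the cubic term; it is only required to be coercive on physical $Q$-tensors. For all initial data of finite energy we construct a global weak solution. It is smooth and physical outside a closed set whose time slices have finite length. We prove the same for the Oseen--Frank flow with arbitrary positive Frank constants. Both results follow from a small energy estimate that uses neither a monotonicity formula nor energy minimality.
\end{abstract}

\section{Introduction}

In the Landau--de Gennes theory, the state of a nematic liquid crystal occupying $\Omega\subset\RR^3$ is a map $Q$ from $\Omega$ to the space $\Q$ of symmetric traceless $3\times3$ matrices. A tensor is called \emph{physical} if its least eigenvalue satisfies $\lambda_1(Q)>-1/3$. Ball and Majumdar \cite{BM} build this constraint into the energy through
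\[
f(Q)=\inf\Big\{\int_{\sS}\rho\ln\rho:\ \rho\geq0,\ \int_{\sS}\rho=1,\ \int_{\sS}\big(n\otimes n-\tfrac13\mathbb I\big)\rho=Q\Big\},
\]
with $f=+\infty$ if $Q$ is not physical. The function $f$ is convex and bounded below. It is smooth on the physical set and tends to $+\infty$ at its boundary \cite{BM,FRSZ}. The free energy is
\begin{equation}\label{energy}
\E[Q]=\int_\Omega W(Q,\nabla Q)+f(Q)-\alpha|Q|^2\,dx,\qquad \alpha\geq0,
\end{equation}
and the standard elastic density is
\begin{equation}\label{elastic}
W=L_1|\nabla Q|^2+L_2\partial_jQ_{ik}\partial_kQ_{ij}+L_3\partial_jQ_{ij}\partial_kQ_{ik}+L_4Q_{lk}\partial_kQ_{ij}\partial_lQ_{ij}.
\end{equation}
The cubic term allows the splay and bend constants to differ. With a polynomial bulk potential it leaves the energy unbounded below, and a main purpose of $f$ is to repair this. The $L^2$ gradient flow of \eqref{energy} is
\begin{equation}\label{flow}
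\partial_tQ=\dv W_p(Q,\nabla Q)-W_Q(Q,\nabla Q)-f'(Q)+2\alpha Q,
\end{equation}
where $p$ stands for the gradient variable and all derivatives are taken within $\Q$.

Lu, Xu and Zhang \cite{LXZ} determined the blowup rates of $f$ and $f'$ in preparation for the analysis of \eqref{flow}, which is their equation (1.10). Their Theorem 1.2 says that $|f'(Q)|$ is comparable to $(\lambda_1(Q)+1/3)^{-1}$ near the physical boundary. In particular,
\begin{equation}\label{rate}
\big(\lambda_1(Q)+\tfrac13\big)^{-1}\leq C\big(1+|f'(Q)|\big)\qquad\text{for every physical }Q.
\end{equation}

Several special cases of the flow are understood. When only $L_1$ is present there is a maximum principle \cite{Wil}. For $L_4=0$ and $L_1>3|L_2+L_3|$, global strong solutions on the torus are constructed in \cite{LLX}, where the set on which they touch the physical boundary is shown to have dimension at most two at almost every time. That set is studied further in \cite{LX}. A planar model with the cubic term and a polynomial potential is treated for small data in \cite{IXZ}. Regularity results for minimizers are given in \cite{BP,EKT,GT}, and for related director models in \cite{HKL,CL}.

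For general elastic constants, even the existence of weak solutions is a difficulty. The term $W_Q$ is quadratic in $\nabla Q$ and has no sign, so it need not pass to weak limits. For the harmonic map flow, Chen and Struwe \cite{CS} overcame the same difficulty with the monotonicity formula of \cite{Str}. No such formula is known for anisotropic energies, and the comparison arguments used for minimizers do not apply to a flow. We show that in three dimensions neither tool is needed.

Our only assumption on the elastic density is
\begin{equation}\label{coercive}
W(Q,p)=A(Q)p\cdot p,\qquad A\text{ smooth and symmetric},\qquad A(Q)>0\ \text{ if }\lambda_1(Q)\geq-\tfrac13 .
\end{equation}
Throughout, $\Omega\subset\RR^3$ is a bounded Lipschitz domain. We write $\PP^3$ for the three-dimensional Hausdorff measure in the parabolic metric, in which space-time has dimension five, and we put $\Sigma_t=\{x:(x,t)\in\Sigma\}$.

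\begin{theorem}\label{thm-BM}
Assume \eqref{coercive}, and let $Q_0\in H^1(\Omega;\Q)$ satisfy $\E[Q_0]<\infty$. There is a map $Q\in L^\infty(0,\infty;H^1)\cap C([0,\infty);L^2)$, with $Q(0)=Q_0$ and $Q(t)-Q_0\in H^1_0$, that has the following properties.
\begin{itemize}
\item[(i)] $Q$ is physical almost everywhere, $f'(Q)\in L^1_{loc}(\Omega\times(0,\infty))$, and \eqref{flow} holds in the sense of distributions. For every $t>0$,
\begin{equation}\label{energy-ineq}
\E[Q(t)]+\int_0^t\!\!\int_\Omega|\partial_tQ|^2\leq\E[Q_0].
\end{equation}
\item[(ii)] $Q$ is smooth and physical at every point outside a relatively closed set $\Sigma\subset\Omega\times(0,\infty)$. For some constant $C$,
\begin{equation}\label{size}
\HH^1(\Sigma_t)\leq C\quad\text{for every }t>0,\qquad \PP^3\big(\Sigma\cap\{t<T\}\big)\leq CT\quad\text{for every }T>0.
\end{equation}
\end{itemize}
\end{theorem}

\begin{remark}
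The theorem applies to \eqref{elastic} whenever
\[
L_*:=L_1+\min\big\{-\tfrac13L_4,\ \tfrac23L_4\big\}>0,\qquad L_*+\tfrac23(L_2+L_3)>0 .
\]
Indeed, the $L_1$ and $L_4$ terms together are at least $L_*|\nabla Q|^2$. Adding a null Lagrangian replaces $(L_2,L_3)$ by $(b,L_2+L_3-b)$. This leaves \eqref{flow} unchanged and shifts $\E$ by a constant. By \cite{LMT}, the resulting form is positive if $-L_*<b<2L_*$ and $L_*+\frac16b+\frac53(L_2+L_3-b)>0$. Both conditions hold for $b$ slightly larger than $-L_*$. Assumption \eqref{coercive} also allows any higher order dependence on $Q$.
\end{remark}

The cubic term is there to recover the Oseen--Frank energy of a director field $n:\Omega\to\sS$, and our method applies to that energy as well. Given $k_1,k_2,k_3>0$, put $k=\min_ik_i$. Up to a null Lagrangian \cite{HKL}, the Oseen--Frank density is
\[
W(n,\nabla n)=k|\nabla n|^2+(k_1-k)(\dv n)^2+(k_2-k)(n\cdot\curl n)^2+(k_3-k)|n\times\curl n|^2 .
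\]
Its gradient flow is
\begin{equation}\label{OF}
\partial_tn=\Pi(n)\big(\dv W_p-W_n\big),\qquad \Pi(n)=\mathbb I-n\otimes n .
\end{equation}
A weak solution is one for which $\iint\partial_tn\cdot\varphi+W_p\cdot\nabla(\Pi(n)\varphi)+W_n\cdot\Pi(n)\varphi=0$ for all $\varphi\in C_c^\infty(\Omega\times(0,\infty);\RR^3)$.

Global weak solutions are known for equal constants \cite{CS} and in two dimensions \cite{HX}. In three dimensions, the associated hydrodynamic system has local strong solutions \cite{HLX} and global measure-valued solutions \cite{Las}. To our knowledge, the global existence of weak solutions of \eqref{OF} with general constants has been open.

\begin{theorem}\label{thm-OF}
Let $k_1,k_2,k_3>0$ and $n_0\in H^1(\Omega;\sS)$. Then \eqref{OF} has a weak solution $n\in L^\infty(0,\infty;H^1(\Omega;\sS))\cap C([0,\infty);L^2)$ with $n(0)=n_0$ and $n(t)-n_0\in H^1_0$. It satisfies the analogue of \eqref{energy-ineq} for the energy $\int_\Omega W$. It is smooth outside a relatively closed set $\Sigma\subset\Omega\times(0,\infty)$ for which \eqref{size} holds.
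\end{theorem}

\begin{remark}
The proof works without change for any closed target manifold $N\subset\RR^m$ and any density $A(u)p\cdot p$ with $A$ smooth and positive definite on $N$. Thus, on three-dimensional domains, the Chen--Struwe theorem extends to all such energies, with the same size of the singular set. We make no claim about uniqueness or about regularity at $\partial\Omega$.
\end{remark}

The main step is to show that small energy at one scale prevents concentration at all smaller scales. Suppose that it does not. Among the balls centered at a point of concentration, choose one with the least energy per unit diameter, and normalize this ratio to one. In the limit, the concentrated energy is carried by a set which balances its own stress and hence has no free end. By the extremal choice, part of this set is a single strand with unit energy per unit length. Before the limit, the energy is too small for the points of concentration to fill the strand, so the strand has a gap. Since free ends are impossible, two strands leave the edge of the gap on the same side. They need more energy than one strand has.

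The study of a defect measure through its stress goes back to Lin \cite{Lin}, and balanced one-dimensional networks were studied by Allard and Almgren \cite{AA}. Both works concern the isotropic case, where monotonicity is available.

Section 2 contains the small energy estimate for the elliptic problem, and Section 3 extends it to the parabolic problem. The two theorems are proved in Section 4.

\section{Small energy estimate for the elliptic problem}

We work in a class of energies that is stable under rescaling. Fix $m\geq1$ and $\Lambda\geq1$. In Sections 2 and 3, constants depend only on $m$ and $\Lambda$ unless stated otherwise.

A pair of smooth functions $F:\RR^m\times\RR^{m\times3}\to\RR$ and $\Phi:\RR^m\to[0,\infty)$ is \emph{admissible} if it satisfies the following conditions. First,
\begin{equation}\label{F}
\begin{gathered}
F(u,0)=0,\qquad F_p(u,0)=0,\qquad \Lambda^{-1}\leq F_{pp}\leq\Lambda,\qquad p\cdot F_p\leq2F,\\
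|F_u|+|F_{uu}|\leq\Lambda|p|^2,\qquad |F_{up}|\leq\Lambda|p| .
\end{gathered}
\end{equation}
Second, for some length $\ell>0$,
\begin{equation}\label{Phi1}
\Phi''\geq-\Lambda\ell^{-2}.
\end{equation}
Third, let $\mathcal G$ be the open $\Lambda^{-1}$-neighborhood of $\{\Phi\leq\Lambda^{-1}\ell^{-2}\}$. If $\ell<1$, we require
\begin{equation}\label{Phi2}
\big(\Phi'(a)-\Phi'(b)\big)\cdot(a-b)\geq-\Lambda\big(|\Phi'(a)|+|\Phi'(b)|\big)|a-b|^2\qquad\text{for }a,b\in\mathcal G .
\end{equation}
No estimate will depend on $\ell$. We set $e=F(u,\nabla u)+\Phi(u)$ and consider
\begin{equation}\label{elliptic}
\dv F_p(u,\nabla u)-F_u(u,\nabla u)-\Phi'(u)=h .
\end{equation}
For $r\leq1$, the map $u(x_0+r\,\cdot)$ solves \eqref{elliptic} for the admissible pair $(r^2F(u,p/r),\,r^2\Phi)$, with length $\ell/r$ and right-hand side $r^2h(x_0+r\,\cdot)$.

\begin{proposition}\label{prop-ell}
There is $\eps_0>0$ with the following property. Let $r\leq1$, let $u\in H^2(B_r)$ solve \eqref{elliptic} for an admissible pair, and suppose that
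\[
\Gamma:=\frac1r\int_{B_r}e+r\int_{B_r}|h|^2\leq\eps_0 .
\]
Then
\begin{gather}
r\int_{B_{r/8}}|\nabla^2u|^2+|\nabla u|^4+|\Phi'(u)|^2\leq C\Gamma,\label{est-a}\\
\Phi''(u)\geq-C\big(r^{-2}+|\Phi'(u)|\big)\quad\text{in }B_{r/8},\label{est-b}\\
\frac1s\int_{B_s}e\leq C\,\frac sr\,\Gamma\quad\text{for }0<s\leq r/8.\label{est-c}
\end{gather}
\end{proposition}

We first prove these bounds when the energy is small at every scale. Call a ball $B_s(x)$ \emph{heavy} if $\int_{B_s(x)}e\geq\eps_1s$, where $\eps_1$ is fixed in the next lemma. This notion is invariant under rescaling.

\begin{lemma}\label{lem-light}
There is $\eps_1>0$ with the following property. Let $r\leq1$, and let $u\in H^2(B_r)$ solve \eqref{elliptic} with $r\int_{B_r}|h|^2\leq\eps_1$. If $B_r$ contains no heavy ball, then \eqref{est-a}--\eqref{est-c} hold with $r/4$ in place of $r/8$. If in addition $r>2\ell$, then $u(B_{r/2})\subset\mathcal G$.
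\end{lemma}

\begin{proof}
We may assume $r=1$.

\step{Step 1: interpolation.} We claim that for $B_{2\rho}(y)\subset B_1$,
\begin{equation}\label{interp}
\int_{B_\rho(y)}|\nabla u|^4\leq C\eps_1\int_{B_{2\rho}(y)}|\nabla^2u|^2+\rho^{-2}|\nabla u|^2 .
\end{equation}
We argue pointwise, in the manner of \cite{MS}. Let $M$ be the maximal function of $|\nabla^2u|\mathbf 1_{B_{2\rho}(y)}$, and let $a_s(x)$ be the mean of $|\nabla u|$ on $B_s(x)$. For a.e.\ $x\in B_\rho(y)$ and all $s\leq\rho$,
\[
|\nabla u(x)|\leq a_s(x)+CsM(x),\qquad a_s(x)\leq C\sqrt{\eps_1}/s .
\]
If $M(x)\geq\sqrt{\eps_1}\rho^{-2}$, the choice $s^2=\sqrt{\eps_1}/M(x)$ gives $|\nabla u|^4\leq C\eps_1M^2$. Otherwise, the choice $s=\rho$ gives $|\nabla u|^4\leq C\eps_1(M^2+\rho^{-2}a_\rho^2)$. Now \eqref{interp} follows from the maximal theorem.

\step{Step 2: the $H^2$ estimate.} Suppose that
\begin{equation}\label{hess}
\Phi''(u)\geq-4\Lambda\big(R^{-2}+|\Phi'(u)|\big)\quad\text{on a ball }B=B_R(y)\subset B_1 .
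\end{equation}
Multiply \eqref{elliptic} by $\partial_i(\eta^2\partial_iu)$, where $\eta\in C_c^\infty(B)$. Integrating by parts and using \eqref{F}, we find
\[
\frac1{2\Lambda}\int\eta^2|\nabla^2u|^2+\int\eta^2\Phi''(u)\partial_iu\cdot\partial_iu\leq C\int\eta^2\big(|\nabla u|^4+|h|^2\big)+|\nabla\eta|^2|\nabla u|^2 .
\]
The equation also gives
\begin{equation}\label{force}
|\Phi'(u)|\leq C\big(|\nabla^2u|+|\nabla u|^2\big)+|h| .
\end{equation}
We combine these with \eqref{hess}, Young's inequality and \eqref{interp}. For all $B_{4\rho}(z)\subset B$ we obtain
\[
\rho^2\int_{B_\rho(z)}|\nabla^2u|^2\leq C\eps_1\rho^2\int_{B_{4\rho}(z)}|\nabla^2u|^2+CJ,\qquad J=\int_Be+R^2|h|^2 .
\]
We absorb the first term on the right as in \cite{Sim}. Let $X<\infty$ be the supremum of the left-hand side over all $B_{8\rho}(z)\subset B$. Covering $B_{4\rho}(z)$ by a fixed number of balls of radius $\rho/2$ centered in it gives $X\leq C\eps_1X+CJ$. Hence, for small $\eps_1$,
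\begin{equation}\label{H2}
R^2\int_{B_{R/2}(y)}|\nabla^2u|^2\leq CJ .
\end{equation}

\step{Step 3: conclusion.} If $\ell\geq1/2$, then \eqref{Phi1} gives \eqref{hess} on $B_{1/2}$.

Let $\ell<1/2$ and $y\in B_{1/2}$. By \eqref{Phi1}, Step 2 applies on $B_\ell(y)$. By \eqref{H2} and Sobolev embedding, the oscillation of $u$ on $B_{\ell/2}(y)$ is at most $C\sqrt{\eps_1}$. This ball is not heavy, so it contains a point where $\Phi(u)\leq C\eps_1\ell^{-2}$. Thus $u(y)\in\mathcal G$ if $\eps_1$ is small. Since \eqref{Phi2} implies $\Phi''\geq-2\Lambda|\Phi'|$ on $\mathcal G$, we again have \eqref{hess} on $B_{1/2}$.

This proves \eqref{est-b}. Estimate \eqref{est-a} follows from \eqref{H2}, Sobolev embedding and \eqref{force}, because $\Gamma\leq2\eps_1$. Finally, $|\nabla(\Phi(u))|\leq|\Phi'(u)||\nabla u|$ is bounded by $C\Gamma$ in $L^{3/2}(B_{1/4})$. Hence $\|e\|_{L^3(B_{1/4})}\leq C\Gamma$, and H\"older's inequality gives \eqref{est-c}.
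\end{proof}

\subsection{Limits of heavy balls}

We use three standard facts; see \cite[Theorem 2.56]{AFP}, \cite[2.10.25]{Fed} and \cite[\S4.7]{EG}.
\begin{itemize}
\item[(M1)] If a Radon measure $\mu$ satisfies $\limsup_{\rho\to0}\mu(B_\rho(x))/(2\rho)\geq1$ at every point of a Borel set $\Sigma$, then $\HH^1\llcorner\Sigma\leq\mu$.
\item[(M2)] For a $\sigma$-compact set $\Sigma$, one has $\int_0^\infty\#(\Sigma\cap\partial B_r)\,dr\leq\HH^1(\Sigma)$.
\item[(M3)] A compact set $K\subset\RR^3$ with $\HH^1(K)<\infty$ has zero capacity. Thus there are smooth functions $0\leq\chi_j\leq1$, vanishing near $K$, with $\chi_j\to1$ a.e.\ and $\nabla\chi_j\to0$ in $L^2$.
\end{itemize}

\begin{lemma}\label{lem-limit}
Let $U$ be an open ball or half-space. Let $u_k$ be $H^2$ solutions of \eqref{elliptic}, for admissible pairs $(F_k,\Phi_k)$ and right-hand sides $h_k$, whose domains eventually contain each compact subset of $U$. Let $\theta_k\to0^+$ and $\mu_k=\theta_k^{-1}e_k\,dx$. Assume that for every compact $K\subset U$,
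\[
\limsup_k\mu_k(K)<\infty,\qquad\theta_k^{-1}\int_K|h_k|^2\to0,
\]
and that for large $k$,
\begin{equation}\label{lower}
\mu_k(B_\rho(x))\geq2\rho-3\rho^2\quad\text{if }B_\rho(x)\subset K\text{ and }B_s(x)\text{ is heavy for some }s\leq\rho .
\end{equation}
Then, along a subsequence, $\mu_k\rightharpoonup\mu$ and there is a relatively closed set $\Sigma\subset U$ with the following properties.
\begin{itemize}
\item[(i)] Every point of $\Sigma$ is the limit of the centers of heavy balls of $u_k$ whose radii tend to zero. Conversely, if heavy balls of infinitely many $u_k$ lie in a fixed compact subset of $U$, then their radii tend to zero and their centers accumulate only on $\Sigma$.
\item[(ii)] $\HH^1\llcorner\Sigma\leq\mu$.
\item[(iii)] If an open set $O\Subset U$ meets $\Sigma$, then $\partial O$ contains at least two points of $\Sigma$.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{Step 1: the set $\Sigma$.} Pass to a subsequence along which $\mu_k\rightharpoonup\mu$ and the sets $\{(x,s):B_s(x)\text{ is heavy for }u_k\}$ converge in the sense of Kuratowski. Let $\Sigma$ consist of those $x\in U$ for which $(x,0)$ lies in the limit. A heavy ball $B_s(x)\subset K$ satisfies $\eps_1s\leq\theta_k\mu_k(K)\to0$, and (i) follows. By \eqref{lower},
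\begin{equation}\label{density}
\mu(\overline B_\rho(x))\geq2\rho-3\rho^2\qquad\text{for }x\in\Sigma\text{ and small }\rho .
\end{equation}
Now (M1) gives (ii). In particular, $\Sigma$ has locally finite length.

\step{Step 2: the limit outside $\Sigma$.} Let $c_k$ be the mean of $u_k$ on a fixed ball compactly contained in $U$. Put
\[
v_k=\frac{u_k-c_k}{\sqrt{\theta_k}},\qquad g_k=\frac{\Phi_k'(u_k)}{\sqrt{\theta_k}},\qquad \phi_k=\frac{\Phi_k(u_k)}{\theta_k},\qquad \bar F_k(p)=\frac{F_k(c_k,\sqrt{\theta_k}\,p)}{\theta_k}.
\]
Along a subsequence, $v_k\rightharpoonup v$ in $H^1_{loc}(U)$ and $\bar F_k\to\bar F$ in $C^1_{loc}$. The map $\bar F_p$ is Lipschitz and strongly monotone.

By (i), each point of $U\setminus\Sigma$ has a neighborhood containing no heavy ball for large $k$. Lemma \ref{lem-light} therefore bounds $v_k$ in $H^2_{loc}(U\setminus\Sigma)$ and $g_k$ in $L^2_{loc}(U\setminus\Sigma)$. Note also that $\partial_i\phi_k=g_k\cdot\partial_iv_k$. Along a further subsequence, locally in $U\setminus\Sigma$, we have
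\[
v_k\to v\ \text{ uniformly and in }H^1,\qquad g_k\rightharpoonup g\ \text{ in }L^2,\qquad \phi_k\to\phi\ \text{ in }L^1 .
\]
Divide \eqref{elliptic} by $\sqrt{\theta_k}$. The term coming from $F_u$ is at most $\Lambda\sqrt{\theta_k}|\nabla v_k|^2$, and $u_k-c_k\to0$ locally uniformly. Hence
\begin{equation}\label{limit-eq}
\dv\bar F_p(\nabla v)=g,\qquad\partial_i\phi=g\cdot\partial_iv\qquad\text{in }U\setminus\Sigma .
\end{equation}
Moreover, $\mu\llcorner(U\setminus\Sigma)=(\bar F(\nabla v)+\phi)\,dx$, so $\phi\in L^1_{loc}(U)$.

Write $\Delta_zv=v(\cdot+z)-v$. There is a constant $C_*$, which may depend on the sequence, such that for every $z$,
\begin{equation}\label{monotone}
\Delta_zg\cdot\Delta_zv\geq-C_*|\Delta_zv|^2\qquad\text{a.e.\ in }U\cap(U-z).
\end{equation}
To see this, we may assume that either $\inf_k\ell_k>0$ or $\ell_k\to0$. In the first case, pass to the limit in the inequality given by \eqref{Phi1}. In the second case, Lemma \ref{lem-light} shows that $u_k$ maps each compact subset of $U\setminus\Sigma$ into $\mathcal G_k$ for large $k$. Then \eqref{Phi2} gives
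\[
\Delta_zg_k\cdot\Delta_zv_k\geq-\Lambda\sqrt{\theta_k}\,\big(|g_k|+|g_k(\cdot+z)|\big)|\Delta_zv_k|^2
\]
locally outside $\Sigma\cup(\Sigma-z)$, and the right-hand side tends to zero in $L^1$ there.

\step{Step 3: the limit is regular across $\Sigma$.} Fix $\eta\in C_c^\infty(U)$ and a small vector $z$. Put $\omega=\Delta_zv$ and $\omega_M=\omega\min\{1,M/|\omega|\}$. Let $\chi_j$ be given by (M3) for the set $(\Sigma\cup(\Sigma-z))\cap\operatorname{supp}\eta$. By \eqref{limit-eq} and \eqref{monotone},
\[
\int\Delta_z\big(\bar F_p(\nabla v)\big)\cdot\nabla(\chi_j\eta^2\omega_M)\leq C_*\int\eta^2|\omega|^2 .
\]
Since $\omega_M$ is bounded, we can let $j\to\infty$. Since $\omega_M\to\omega$ in $H^1_{loc}$, we can then let $M\to\infty$. Strong monotonicity yields
\[
\int\eta^2|\nabla\Delta_zv|^2\leq C\int\big(C_*\eta^2+|\nabla\eta|^2\big)|\Delta_zv|^2=O(|z|^2).
\]
Thus $v\in H^2_{loc}(U)$, and so $g\in L^2_{loc}(U)$ and $g\cdot\partial_iv\in L^{3/2}_{loc}(U)$. Almost every line parallel to a coordinate axis misses $\Sigma$. Hence \eqref{limit-eq} gives $\phi\in W^{1,3/2}_{loc}(U)$.

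It follows that $\bar F(\nabla v)+\phi\in L^3_{loc}(U)$, so its integral over $B_\rho(x)$ is $O(\rho^2)$. By \eqref{density}, the measure $\nu=\mu\llcorner\Sigma$ gives positive mass to every open set that meets $\Sigma$.

\step{Step 4: the stress on $\Sigma$.} Define
\[
T^k_{ij}=\theta_k^{-1}\big(e_k\delta_{ij}-\partial_iu_k\cdot(F_k)_{p_j}(u_k,\nabla u_k)\big).
\]
Since $u_k\in H^2$, equation \eqref{elliptic} gives $\partial_jT^k_{ij}=-\theta_k^{-1}h_k\cdot\partial_iu_k$. This tends to zero in $L^1_{loc}(U)$. By \eqref{F}, $|T^k|\leq Ce_k/\theta_k$ and $\tr T^k\geq e_k/\theta_k$. Hence a subsequence of $T^k\,dx$ converges to a divergence-free matrix measure $T$ with $|T|\leq C\mu$ and $\tr T\geq\mu$.

Outside $\Sigma$ we have $T=T^0dx$, where
\[
T^0_{ij}=(\bar F(\nabla v)+\phi)\delta_{ij}-\partial_iv\cdot\bar F_{p_j}(\nabla v).
\]
By Step 3, $T^0\in W^{1,1}_{loc}(U)$. Its divergence vanishes outside the null set $\Sigma$, and therefore in all of $U$. Consequently $S=T-T^0dx=T\llcorner\Sigma$ satisfies
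\begin{equation}\label{stress}
\dv S=0,\qquad|S|\leq C\nu,\qquad\tr S\geq\nu .
\end{equation}

\step{Step 5: proof of (iii).} Suppose that $\partial O\cap\Sigma\subset\{q\}$ for some $q\in\partial O$. Let $\zeta_\rho$ be a smooth function that vanishes on $B_\rho(q)$ and equals one outside $B_{2\rho}(q)$, with $|\nabla\zeta_\rho|\leq C/\rho$. The set $(\Sigma\cap O)\setminus B_{\rho/2}(q)$ is compact, so some $\chi\in C_c^\infty(O)$ equals one near it.

Test \eqref{stress} with $\xi=\chi\zeta_\rho\,(x-q)$. On $\Sigma\setminus O$ we have $\nabla\xi=0$. On $\Sigma\cap O$ we have $\nabla\xi=\nabla(\zeta_\rho\,(x-q))$. This is bounded independently of $\rho$ and equals the identity outside $B_{2\rho}(q)$. Therefore
\[
\nu\big(O\setminus B_{2\rho}(q)\big)\leq C\nu\big(B_{2\rho}(q)\setminus B_\rho(q)\big)\longrightarrow0\qquad\text{as }\rho\to0 .
\]
Thus $\nu(O)=0$. By Step 3, $O$ does not meet $\Sigma$.
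\end{proof}

\subsection{Proof of Proposition \ref{prop-ell}}

\begin{proof}
Let $r=1$. By Lemma \ref{lem-light}, it suffices to show that $B_{1/2}$ contains no heavy ball when $\eps_0$ is small. Suppose instead that there are solutions $u_k$, each with a heavy ball in $B_{1/2}$, such that $\Gamma\leq\gamma_k\to0$.

\step{Step 1: choice of the normalization.} Define
\[
\theta_k=\inf\Big\{\frac1{2\rho}\Big(\int_{B_\rho(x)}e_k+\sqrt{\gamma_k}\,\rho^2\Big):\ B_\rho(x)\subset B_1,\ B_s(x)\text{ is heavy for some }s\leq\rho\Big\}.
\]
Since $u_k\in H^2(B_1)$, we have $e_k\in L^3(B_1)$. Hence
\begin{equation}\label{smin}
\text{for each fixed $k$, the radii of the heavy balls have a positive lower bound.}
\end{equation}
In particular $\theta_k>0$. Taking $\rho=1/2$ shows that $\theta_k\to0$.

Choose a ball, of radius $\rho_k$, for which the quotient is at most $(1+1/k)\theta_k$. Then $\sqrt{\gamma_k}\rho_k\leq3\theta_k$ for $k\geq2$. Rescale this ball to $B_1$, keep the notation $u_k$, and put $\mu_k=\theta_k^{-1}e_k\,dx$. We now have
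\[
\mu_k(B_1)\leq2+\frac2k,\qquad\int_{B_1}|h_k|^2\leq\rho_k\gamma_k\leq3\sqrt{\gamma_k}\,\theta_k .
\]
By the definition of $\theta_k$, inequality \eqref{lower} holds for balls contained in $B_1$. There is a heavy ball centered at $0$, and its radius is at most $3\theta_k/\eps_1$. Lemma \ref{lem-limit} with $U=B_1$ therefore gives $\mu$ and $\Sigma$ with
\[
0\in\Sigma,\qquad\mu(B_1)\leq2 .
\]

\step{Step 2: isolating one strand.} By Lemma \ref{lem-limit}(iii), every sphere $\partial B_r$ with $0<r<1$ contains at least two points of $\Sigma$. By (M2) and Lemma \ref{lem-limit}(ii), every open spherical shell centered at $0$ has $\mu$-mass at least twice its width. Since the total mass is at most $2$, almost every sphere contains exactly two points of $\Sigma$, and
\begin{equation}\label{shell}
\mu(\{r\leq|x|\leq r'\})\leq2(r'-r)\qquad\text{for }0<r<r'<1 .
\end{equation}

Fix $r_0$ with $\Sigma\cap\partial B_{r_0}=\{a,b\}$. Choose $\sigma>0$ so that $\overline B_{2\sigma}(a)$ and $\overline B_{2\sigma}(b)$ are disjoint subsets of $B_1$. Since $\Sigma$ is closed, there is $\tau\in(0,1-r_0)$ such that the shell $Y=\{r_0\leq|x|\leq r_0+\tau\}$ satisfies
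\[
\Sigma\cap Y\subset B_\sigma(a)\cup B_\sigma(b).
\]
For every $r\in(r_0,r_0+\tau]$, the set $\Sigma\cap\partial B_r$ meets $B_\sigma(a)$. Otherwise the boundary of $B_{r_0}\cup(B_r\cap B_{2\sigma}(a))$ would meet $\Sigma$ only at $b$, contrary to Lemma \ref{lem-limit}(iii). The same holds for $B_\sigma(b)$, so $\mu(Y\cap B_\sigma(b))\geq\tau$.

Put $N=Y\cap\overline B_{2\sigma}(a)$. This set is compact, and \eqref{shell} gives
\begin{equation}\label{one-strand}
\limsup_k\mu_k(N)\leq\mu(N)\leq\tau .
\end{equation}

\step{Step 3: finding a gap.} Let $r_k$ maximize the continuous function $\mu_k(N\cap B_r)-\frac32(r-r_0)$ over $[r_0,r_0+\tau]$. The maximum is nonnegative, so \eqref{one-strand} gives $r_k\leq r_0+\frac34\tau$ for large $k$. Put $N_k=N\setminus B_{r_k}$. By maximality,
\begin{equation}\label{sun}
\mu_k(N_k\cap B_{r_k+s})\leq\tfrac32s\qquad\text{for }0\leq s\leq\tau/4 .
\end{equation}
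We may assume that $r_k\to r_\infty$. By Step 2, $\Sigma$ meets $\partial B_r\cap B_\sigma(a)$ for every $r\in(r_\infty,r_0+\tau)$. By Lemma \ref{lem-limit}(i), $N_k$ then contains heavy balls whose centers $x$ satisfy $|x|-r_k\to0$.

Among the heavy balls contained in $N_k$, choose $B_{s_k}(x_k)$ with $|x_k|$ minimal. The minimum is attained because of \eqref{smin}. Put $d_k=|x_k|-r_k$. Then $0<s_k\leq d_k\to0$. Also $x_k\in B_{3\sigma/2}(a)$ for large $k$, since these centers accumulate only on $\Sigma\cap N$. By \eqref{sun},
\begin{equation}\label{tiny}
\eps_1s_k\leq\theta_k\,\mu_k(N_k\cap B_{r_k+2d_k})\leq3\theta_kd_k,\qquad\text{so}\qquad s_k/d_k\to0 .
\end{equation}

\step{Step 4: blowup at the edge of the gap.} We may assume that $x_k/|x_k|$ converges to a unit vector $\mathbf e$. Consider the maps $y\mapsto u_k(x_k+d_ky)$ on the half-space $U=\{y\cdot\mathbf e>-1\}$, with the same numbers $\theta_k$. Their normalized energy measures are $\mu_k'(E)=d_k^{-1}\mu_k(x_k+d_kE)$. Locally uniformly in $y$,
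\[
|x_k+d_ky|=r_k+d_k\big(1+y\cdot\mathbf e+o(1)\big).
\]
Hence, for compact $K\subset U$ and large $k$, we have $x_k+d_kK\subset N_k$, and \eqref{sun} gives
\[
\mu_k'(K)\leq\tfrac32\big(1+\max_{y\in K}y\cdot\mathbf e\big)+o(1).
\]
The remaining hypotheses of Lemma \ref{lem-limit} are preserved by this rescaling. We obtain $\mu'$ and $\Sigma'$ with
\begin{equation}\label{upper}
\mu'(B_L\cap U)\leq\tfrac32(1+L)\qquad\text{for all }L>0 .
\end{equation}

By \eqref{tiny}, $0\in\Sigma'$. By the minimality of $|x_k|$, we have $\Sigma'\subset\{y\cdot\mathbf e\geq0\}$. Apply Lemma \ref{lem-limit}(iii) to $O=B_r\cap\{y\cdot\mathbf e>-1/2\}$. The flat part of $\partial O$ misses $\Sigma'$, so every sphere $\partial B_r$ contains at least two points of $\Sigma'$. By (M2) and Lemma \ref{lem-limit}(ii),
\[
\mu'(B_L\cap U)\geq2L .
\]
For $L>3$ this contradicts \eqref{upper}.
\end{proof}

\section{Small energy estimate for the parabolic problem}

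For an admissible pair we now consider
\begin{equation}\label{parabolic}
\partial_tu=\dv F_p(u,\nabla u)-F_u(u,\nabla u)-\Phi'(u),
\end{equation}
and we write $w=\partial_tu$. We call a solution on a cylinder $B\times I$ \emph{strong} if $u\in L^\infty(I;H^2)$ and $w\in C(I;L^2)\cap L^2(I;H^1)$. At every time, a strong solution solves \eqref{elliptic} with $h=w(t)$. For $\eta\in C_c^\infty(B)$ it satisfies
\begin{equation}\label{local-energy}
\frac d{dt}\int\eta^2e=-\int\eta^2|w|^2-2\int\eta\,\partial_j\eta\,F_{p_j}\cdot w .
\end{equation}

\begin{proposition}\label{prop-par}
There is $\eps_2>0$ with the following property. Let $r\leq1$, and let $u$ be a strong solution on $B_r\times[t_1-r^2,t_1]$ with
\[
\Gamma:=\frac1{r^3}\int_{t_1-r^2}^{t_1}\int_{B_r}e\leq\eps_2 .
\]
Then for every $t\in[t_1-r^2/4,t_1]$,
\[
r\int_{B_{r/128}\times\{t\}}|\partial_tu|^2+|\nabla^2u|^2+|\Phi'(u)|^2\leq C\Gamma .
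\]
\end{proposition}

\begin{proof}
Let $r=1$ and $t_1=0$. We first find a sphere near which the energy stays small at all scales and all times. We then show that no concentration appears inside it. Put
\[
\Theta(x,t,s)=\frac1s\int_{B_s(x)}e(t),\qquad D(x,t,s)=\frac1s\int_{t-s^2}^t\int_{B_s(x)}|w|^2 .
\]

\step{Step 1: consequences of the energy identity.} We have $|F_p|\leq C\sqrt e$. Hence \eqref{local-energy}, integrated from a suitable time in $(-1,-3/4)$, gives
\begin{equation}\label{global}
\sup_{-3/4\leq t\leq0}\int_{B_{3/4}}e(t)+\int_{-3/4}^0\int_{B_{3/4}}|w|^2\leq C\Gamma .
\end{equation}
Next let $\eta$ be a cutoff between $B_{s/2}(x)$ and $B_s(x)$, and put $E=\int\eta^2e$. By \eqref{local-energy}, $|E'|\leq s^{-2}E+C\int_{B_s(x)}|w|^2$. Gronwall's inequality, applied in either direction of time, yields
\begin{equation}\label{transfer}
\Theta(x,t',s/2)\leq C\big(\Theta(x,t'',s)+D(x,t,s)\big)\qquad\text{for }t',t''\in[t-s^2,t].
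\end{equation}

\step{Step 2: a good sphere.} Push the measure $|w|^2dx\,dt$ on $B_{3/4}\times(-3/4,0)$ forward to $\RR$ by the map $(x,t)\mapsto|x|$. By \eqref{global} and the weak type maximal inequality, there is $R\in(1/4,1/2)$ at which the maximal function of this measure is at most $C\Gamma$. Thus
\begin{equation}\label{D-small}
D(x,t,s)\leq C\Gamma\qquad\text{for }|x|=R,\quad-\tfrac12\leq t\leq0,\quad0<s\leq\tfrac14 .
\end{equation}
We claim that $\Theta(x,t,s)\leq C\Gamma$ in the same range.

Let $\kappa\leq1/32$ and $K\geq1$ be constants to be chosen, and suppose that $\Theta(x,t,s)\leq K\Gamma$. By \eqref{D-small}, there is $t'\in[t-(2\kappa s)^2,t]$ with $s\int_{B_s(x)}|w(t')|^2\leq C\kappa^{-2}\Gamma$. By \eqref{transfer}, $\Theta(x,t',s/2)\leq CK\Gamma$. If $\eps_2$ is small in terms of $\kappa$ and $K$, Proposition \ref{prop-ell} applies to $u(t')$ on $B_{s/2}(x)$. Estimate \eqref{est-c} gives
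\[
\Theta(x,t',2\kappa s)\leq C\kappa(K+\kappa^{-2})\Gamma .
\]
We return to time $t$ by using \eqref{transfer} at radius $2\kappa s$:
\[
\Theta(x,t,\kappa s)\leq C_1(\kappa K+\kappa^{-1})\Gamma,
\]
where $C_1$ does not depend on $\kappa$ or $K$. Fix $\kappa$ with $C_1\kappa\leq1/2$. Then fix $K\geq2C_1/\kappa$ so large that \eqref{global} implies $\Theta(x,t,1/4)\leq K\Gamma$. By induction, $\Theta(x,t,\kappa^j/4)\leq K\Gamma$ for all $j\geq0$. This proves the claim.

For $x\in B_R$ put $d(x)=(R-|x|)/4$. The ball $B_{2d(x)}(x)$ lies in a ball of radius $6d(x)$ centered on $\partial B_R$. If $6d(x)\leq1/4$ we use the claim and \eqref{D-small}; otherwise we use \eqref{global}. In both cases,
\begin{equation}\label{whitney}
\Theta(x,t,2d(x))+D(x,t,2d(x))\leq C\Gamma\qquad\text{for }x\in B_R,\quad-\tfrac12\leq t\leq0 .
\end{equation}

\step{Step 3: propagation inside the sphere.} By \eqref{global}, there is $t_0\in(-1/2,-1/4)$ with $\int_{B_{3/4}}|w(t_0)|^2\leq C\Gamma$. The function
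\[
M(t)=\sup_{x\in B_R}\ d(x)\int_{B_{d(x)}(x)}|w(t)|^2
\]
is continuous, and $M(t_0)\leq C\Gamma$.

Suppose that $M\leq\eps_0/2$ on $[t_0,t]$. By \eqref{whitney}, if $\eps_2$ is small, Proposition \ref{prop-ell} applies on every ball $B_{d(y)}(y)$ at each time in $[t_0,t]$. Fix $x\in B_R$ and write $d=d(x)$. For $y\in B_{2d}(x)$ we have $d/2\leq d(y)\leq3d/2$. A covering argument shows that $V=|\nabla u|^2+|\Phi'(u)|$ satisfies
\[
\|V\|_{L^2(B_{2d}(x))}\leq Cd^{-1/2},\qquad\Phi''(u)\geq-C(d^{-2}+V)\quad\text{in }B_{2d}(x).
\]
Let $\eta$ be a cutoff between $B_d(x)$ and $B_{2d}(x)$. Differentiate \eqref{parabolic} in time and test with $\eta^2w$. By \eqref{F},
\[
\frac d{dt}\int\eta^2|w|^2+c\int|\nabla(\eta w)|^2\leq C\int V|\eta w|^2+\frac C{d^2}\int_{B_{2d}(x)}|w|^2 .
\]
By H\"older's and Sobolev's inequalities, the first term on the right is at most $Cd^{-1/2}\|\eta w\|_2^{1/2}\|\nabla(\eta w)\|_2^{3/2}$. Young's inequality now gives
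\[
\frac d{dt}\int\eta^2|w|^2\leq\frac C{d^2}\int_{B_{2d}(x)}|w|^2\qquad\text{on }[t_0,t].
\]
If $t-d^2\geq t_0$, we integrate from a time in $[t-d^2,t]$ and average over that time. Otherwise we integrate from $t_0$. In either case,
\[
d\int_{B_d(x)}|w(t)|^2\leq CD(x,t,2d)+C\Gamma\leq C\Gamma .
\]
Hence $M(t)\leq C\Gamma\leq\eps_0/4$ for small $\eps_2$. By continuity, $M\leq C\Gamma$ on $[t_0,0]$. Since $d(0)\geq1/16$, Proposition \ref{prop-ell} on $B_{d(0)}$ completes the proof.
\end{proof}

\section{Existence and partial regularity of the flows}

In both theorems, $W(u,p)=A(u)p\cdot p$, where $A$ is positive definite on a compact set: the closure of the physical set in $\Q\simeq\RR^5$, or the sphere $\sS\subset\RR^3$. We modify $A$ away from that set so that it is smooth, constant near infinity, and satisfies $A\geq2a>0$ everywhere. Put $G(u,p)=W(u,p)-a|p|^2$ and, for $\delta>0$,
\[
F_\delta(u,p)=a|p|^2+\frac2\delta\Big(\sqrt{1+\delta G(u,p)}-1\Big).
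\]
The second term is convex in $p$, and it is a concave function of $G$ vanishing at $G=0$. Differentiation shows that \eqref{F} holds with $\Lambda$ independent of $\delta$. Moreover, $F_\delta\uparrow W$ as $\delta\downarrow0$, and
\begin{equation}\label{subcritical}
|(F_\delta)_u|+|(F_\delta)_{uu}|\leq C_\delta|p|,\qquad|(F_\delta)_{up}|\leq C_\delta .
\end{equation}
We lower the energy of large gradients in this way in order to keep the inequality $p\cdot F_p\leq2F$. Adding a higher order term to the energy would destroy the sign of the trace of the stress.

\begin{lemma}\label{lem-approx}
Let $\Phi\geq0$ be smooth with bounded Hessian, and let $u_0\in H^1(\Omega)$. Then \eqref{parabolic} with $F=F_\delta$ has a global solution with $u(0)=u_0$ and $u(t)-u_0\in H_0^1$. It is strong on every cylinder compactly contained in $\Omega\times(0,\infty)$, and
\[
\int_\Omega e(t)+\int_0^t\!\!\int_\Omega|\partial_tu|^2\leq\int_\Omega e(0)\qquad\text{for all }t>0 .
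\]
\end{lemma}

\begin{proof}
In this proof, constants may depend on $\delta$, $\Phi$ and $u_0$. Let $X_j$ be the span of the first $j$ Dirichlet eigenfunctions. Let $u_j$ be the $L^2$ gradient flow of the energy in $u_0+X_j$, starting at $u_0$, and put $w_j=\partial_tu_j$. The energy identity bounds $u_j$ in $L^\infty_tH^1$ and $w_j$ in $L^2_tL^2$.

By \eqref{subcritical}, the second variation of the energy at $u_j$ in a direction $\varphi\in H_0^1$ is at least
\[
\Lambda^{-1}\|\nabla\varphi\|_2^2-C\big(\|\nabla\varphi\|_2\|\varphi\|_2+\|\nabla u_j\|_2\|\varphi\|_4^2+\|\varphi\|_2^2\big)\geq(2\Lambda)^{-1}\|\nabla\varphi\|_2^2-C\|\varphi\|_2^2 .
\]
Thus $\frac d{dt}\|w_j\|_2^2+\Lambda^{-1}\|\nabla w_j\|_2^2\leq C\|w_j\|_2^2$. It follows that $w_j$ is bounded in $L^\infty_tL^2\cap L^2_tH_0^1$ away from $t=0$.

A subsequence of $u_j$ converges in $C_{loc}([0,\infty);L^2)$ to some $u$. Test the equation with $u_j-u_0-\pi_j(u-u_0)$, where $\pi_j$ is the projection onto $X_j$. The terms $w_j$, $F_u$ and $\Phi'$ are bounded in $L^2$ on finite time intervals. Strong monotonicity of $F_p$ therefore gives $\nabla u_j\to\nabla u$ in $L^2$ there, and $u$ solves \eqref{parabolic}. The energy inequality follows by lower semicontinuity.

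For $t$ in a compact subset of $(0,\infty)$, the function $\dv F_p(u,\nabla u)$ is bounded in $L^2(\Omega)$. Since $F_{up}$ is bounded, difference quotients bound $u(t)$ in $H^2_{loc}(\Omega)$. Finally, differentiating the equation in time gives $\partial_tw\in L^2_{loc}((0,\infty);H^{-1})$. Hence $w\in C((0,\infty);L^2)$.
\end{proof}

\begin{lemma}\label{lem-compact}
Let $u_\delta$ be the solutions from Lemma \ref{lem-approx} for a fixed $u_0$ and pairs $(F_\delta,\Phi_\delta)$ that are admissible with a fixed $\Lambda$. Suppose that their initial energies are at most $E_0$. Then, along a sequence $\delta\to0$, we have $u_\delta\to u$ in $C_{loc}([0,\infty);L^2)$. There is a relatively closed set $\Sigma^0\subset\Omega\times(0,\infty)$ satisfying \eqref{size} such that, locally outside $\Sigma^0$:
\begin{itemize}
\item[(i)] $\partial_tu_\delta$, $\nabla^2u_\delta$ and $\Phi_\delta'(u_\delta)$ are bounded in $L^\infty_tL^2_x$;
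\item[(ii)] $u_\delta\to u$ uniformly, $\nabla u_\delta\to\nabla u$ in $L^2$, and $\Phi_\delta'(u_\delta)\rightharpoonup g$ in $L^2$ for some $g$;
\item[(iii)] $u$ is continuous, and $\partial_tu=\dv W_p-W_u-g$ almost everywhere.
\end{itemize}
\end{lemma}

\begin{proof}
By the energy inequality, we can choose a sequence along which $u_\delta$ converges as stated and $e_\delta\,dx\,dt$ converges to a measure $\mathfrak m$. For every time interval $I$ we have $\mathfrak m(\Omega\times I)\leq E_0|I|$.

Let $\Sigma^0$ be the set of points that have no neighborhood on which (i) holds. It is relatively closed. Put $Z_r(x,t)=\overline B_r(x)\times[t-r^2,t+r^2]$. If $z=(x,t)\in\Sigma^0$, then
\[
\mathfrak m(Z_r(z))\geq\eps_2r^3\qquad\text{whenever }r\leq1\text{ and }Z_r(z)\subset\Omega\times(0,\infty).
\]
Otherwise Proposition \ref{prop-par}, with $t_1=t+r^2/8$, would give (i) near $z$. The Vitali covering lemma now yields $\PP^3(\Sigma^0\cap\{t<T\})\leq CE_0T$.

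Fix $t>0$ and a compact subset of $\Sigma^0_t$. For small $r$, any $J$ disjoint closed balls of radius $r$ centered in this subset satisfy $J\eps_2r^3\leq2E_0r^2$. Hence $\HH^1(\Sigma^0_t)\leq CE_0$.

Statement (ii) follows from (i) by compactness, after passing to a further subsequence. It allows us to pass to the limit in \eqref{parabolic}, which gives (iii).
\end{proof}

We also use the following standard bootstrap. Let $u$ be continuous, with $\partial_tu$ and $\nabla^2u$ locally in $L^\infty_tL^2_x$. Suppose that it solves a system
\begin{equation}\label{bootstrap}
B(u)\partial_tu=A^{ij}(u)\partial_i\partial_ju+H(u,\nabla u),\qquad|H(u,p)|\leq C(1+|p|^2),
\end{equation}
where all coefficients are smooth and both $B$ and $(A^{ij})$ are symmetric and positive definite. Then $u$ is smooth. Indeed, $\nabla u\in L^6_{loc}$. The interior $L^q$ estimates for parabolic systems with continuous coefficients \cite{Sol} improve this in turn to $L^{15/2}_{loc}$, to $L^{15}_{loc}$, and to H\"older continuity. Schauder estimates then apply.

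\subsection{Proof of Theorem \ref{thm-BM}}

\begin{proof}
\textbf{Step 1: construction.} Let
\[
f_\delta(Q)=\min_{P\in\Q}\Big\{f(P)+\frac{|P-Q|^2}{2\delta}\Big\}.
\]
The minimizer $J_\delta Q$ is physical, and
\[
f_\delta'(Q)=f'(J_\delta Q)=\delta^{-1}(Q-J_\delta Q).
\]
By the implicit function theorem $f_\delta$ is smooth. It satisfies $0\leq f_\delta''\leq\delta^{-1}$, and $f_\delta\uparrow f$ as $\delta\downarrow0$. Since the physical set is bounded, there is $C_0$ such that $\Phi_\delta=f_\delta-\alpha|Q|^2+C_0\geq0$ for all small $\delta$. The pairs $(F_\delta,\Phi_\delta)$ are admissible with $\ell=1$. Their energies at $Q_0$ are at most $\E[Q_0]+C_0|\Omega|$.

Let $Q_\delta\to Q$ and $\Sigma^0$ be given by Lemma \ref{lem-compact}. In the energy inequality for $Q_\delta$, bound $F_\delta$ and $f_\delta$ from below by $F_{\delta'}$ and $f_{\delta'}$, with $\delta'\geq\delta$ fixed. Let $\delta\to0$ using lower semicontinuity, and then let $\delta'\to0$ using monotone convergence. This gives \eqref{energy-ineq}.

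Locally outside $\Sigma^0$, the functions $f'(J_\delta Q_\delta)$ are bounded in $L^\infty_tL^2_x$. Hence $J_\delta Q_\delta(t)\to Q(t)$ in $L^2$ there, for every $t$. By \eqref{rate} and Fatou's lemma,
\begin{equation}\label{inverse}
\big(\lambda_1(Q(t))+\tfrac13\big)^{-1}\ \text{ is bounded in }L^2_x\text{ for all }t,\text{ locally outside }\Sigma^0 .
\end{equation}
In particular $Q$ is physical a.e., so $f'(J_\delta Q_\delta)\to f'(Q)$ locally in measure. Therefore $g=f'(Q)-2\alpha Q$, and \eqref{flow} holds outside $\Sigma^0$.

\step{Step 2: the equation holds across $\Sigma^0$.} For a.e.\ $t$ we have $\partial_tQ(t)\in L^2(\Omega)$, and \eqref{flow} holds in $\Omega\setminus\Sigma^0_t$. Fix such a $t$. Let $\varphi\in H^1\cap L^\infty$ have compact support in $\Omega$, and let $\chi_j$ be given by (M3) for $\Sigma^0_t\cap\operatorname{supp}\varphi$. Then
\begin{equation}\label{test}
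\int\chi_j\,f'(Q)\cdot\varphi=-\int W_p\cdot\nabla(\chi_j\varphi)-\int\chi_j\big(\partial_tQ+W_Q-2\alpha Q\big)\cdot\varphi .
\end{equation}
Since $W_p\in L^2$ and $W_Q\in L^1$, the right-hand side converges to the same expression with $\chi_j=1$.

The function $f$ is bounded below, and it is bounded above on some ball $\{|P|\leq c\}$. Insert $P=cf'(Q)/|f'(Q)|$ into the convexity inequality $f(P)\geq f(Q)+f'(Q)\cdot(P-Q)$. This gives
\[
c|f'(Q)|\leq f'(Q)\cdot Q+C .
\]
Now take $\varphi=\eta Q$ in \eqref{test}, with $0\leq\eta\in C_c^\infty(\Omega)$. By Fatou's lemma,
\[
\int\eta|f'(Q(t))|\leq C_\eta\big(1+\|\partial_tQ(t)\|_2\big).
\]
Hence $f'(Q)\in L^1_{loc}(\Omega\times(0,\infty))$. We may now let $j\to\infty$ in \eqref{test} for every smooth $\varphi$ and integrate in time. This proves (i).

\step{Step 3: the contact set.} Let $\Sigma^1$ be the set of points outside $\Sigma^0$ at which $\lambda_1(Q)=-1/3$, and put $\Sigma=\Sigma^0\cup\Sigma^1$. Since $Q$ is continuous outside $\Sigma^0$, the set $\Sigma$ is relatively closed. Locally outside $\Sigma$, equation \eqref{flow} has the form \eqref{bootstrap}, so $Q$ is smooth there. It remains to show that $\PP^3(\Sigma^1)=0$ and that $\HH^1(\Sigma^1_t)=0$ for every $t$.

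By \eqref{inverse}, the function
\[
\Psi=|\nabla^2Q|^2+|\partial_tQ|^2+\big(\lambda_1(Q)+\tfrac13\big)^{-2}
\]
is locally integrable outside $\Sigma^0$. The usual covering argument \cite[\S2.4]{EG} shows that
\begin{equation}\label{vanish}
r^{-3}\iint_{Z_r(z)}\Psi\longrightarrow0\quad\text{as }r\to0,\qquad\text{for }\PP^3\text{-a.e.\ }z\notin\Sigma^0 .
\end{equation}

Suppose that \eqref{vanish} holds at some $z\in\Sigma^1$. Let $n$ be a unit eigenvector of $Q(z)$ for the eigenvalue $-1/3$, and put $q=n\cdot Qn+1/3$. Then $q$ is continuous, $q\geq\lambda_1(Q)+1/3\geq0$, and $q(z)=0$. Let $q_r$ be the mean of $q$ on $Z_r(z)$.

By the parabolic Poincar\'e inequality, there is an affine function of $x$ from which $q$ differs, in the mean over $Z_r(z)$, by at most
\[
Cr^2\Big(r^{-5}\iint_{Z_r(z)}\Psi\Big)^{1/2}=o(r).
\]
An affine function has the same mean on all concentric cylinders, so $q_r-q_{r/2}=o(r)$. Summing over dyadic radii and using $q(z)=0$ gives $q_r=o(r)$. Jensen's inequality then yields
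\[
r^{-3}\iint_{Z_r(z)}\Psi\geq r^{-3}\iint_{Z_r(z)}q^{-2}\geq c\,r^2q_r^{-2}\longrightarrow\infty .
\]
This contradicts \eqref{vanish}. Hence $\PP^3(\Sigma^1)=0$.

For each fixed $t$, the function $|\nabla^2Q(t)|^2+(\lambda_1(Q(t))+1/3)^{-2}$ is locally integrable in $\Omega\setminus\Sigma^0_t$. The same argument, with $r^{-1}\int_{B_r}$ in place of $r^{-3}\iint_{Z_r}$, gives $\HH^1(\Sigma^1_t)=0$. This proves (ii).
\end{proof}

\subsection{Proof of Theorem \ref{thm-OF}}

\begin{proof}
Choose a smooth $P\geq0$ with bounded Hessian that equals $\dist(\cdot,\sS)^2$ on a tubular neighborhood of $\sS$ and is bounded away from zero outside it. Put $\Phi_\delta=\delta^{-2}P$ and $\ell=\delta$. For large $\Lambda$, inequality \eqref{Phi1} holds and $\mathcal G$ lies in the tubular neighborhood.

To check \eqref{Phi2}, let $\pi$ be the nearest point projection, and put $\nu_y=y-\pi(y)=\frac12P'(y)$. Since $\nu_y$ is normal at $\pi(y)$, we have $|\nu_y\cdot(\pi(y)-\pi(z))|\leq C|\nu_y||y-z|^2$ for $y,z\in\mathcal G$. Therefore
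\[
(\nu_y-\nu_z)\cdot(y-z)=|\nu_y-\nu_z|^2+(\nu_y-\nu_z)\cdot(\pi(y)-\pi(z))\geq-C(|\nu_y|+|\nu_z|)|y-z|^2 .
\]
Thus $(F_\delta,\Phi_\delta)$ is admissible with $\Lambda$ independent of $\delta$. Its energy at $n_0$ is at most $\int_\Omega W(n_0,\nabla n_0)$.

Let $u_\delta\to n$ and $\Sigma=\Sigma^0$ be given by Lemma \ref{lem-compact}. The energy bound forces $n$ to take values in $\sS$, and the energy inequality follows as in the previous proof. Locally outside $\Sigma$, $u_\delta\to n$ uniformly and $\Phi_\delta'(u_\delta)$ is normal to $\sS$ at $\pi(u_\delta)$. Hence $\Pi(n)g=0$, and \eqref{OF} holds a.e.\ outside $\Sigma$.

Since $n$ is continuous outside $\Sigma$, we may write \eqref{OF} locally in a chart of $\sS$. There it takes the form \eqref{bootstrap}, with $B$ the metric. So $n$ is smooth outside $\Sigma$.

Finally, let $\varphi\in C_c^\infty(\Omega\times(0,\infty);\RR^3)$. For a.e.\ $t$, test \eqref{OF} with $\chi_j\Pi(n)\varphi$, where $\chi_j$ is given by (M3) for $\Sigma_t\cap\operatorname{supp}\varphi(t)$. Since $\Pi(n)\varphi\in H^1\cap L^\infty$, we can let $j\to\infty$ as in \eqref{test}. Integration in time gives the weak formulation.
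\end{proof}

\end{document}
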